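\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbf E}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{Approximation Schemes for Inventory Control in\\ Assemble-to-Order Systems and General Supply Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study inventory networks with an arbitrary acyclic Bill of Materials, deterministic lead times, compound Poisson demand, and backlogging. They include Assemble-to-Order (ATO) systems, distribution systems, and multi-echelon mixtures of assembly and distribution. We show how to compute a policy whose long-run average cost is within a factor $1+\eps$ of the minimum over all non-anticipating policies. For every ATO system the computation takes quasi-polynomial time. For general networks we assume that cost ratios and the material content of an order are bounded, and that lead time demands are not almost all tiny. The time is then polynomial if each item has a bounded number of uses, and quasi-polynomial otherwise. The time bounds do not grow with the lead times or with the scale of demand. These statements are for divisible goods. Integer quantities add a cost that is independent of lead times and demand rates, so we also obtain asymptotically optimal policies for every network. The policy sets inventory position targets by low-degree polynomials of recent demand, whose coefficients come from one convex program. We prove that a low degree suffices by applying a near-optimal plan to a randomly thinned copy of the demand.
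\end{abstract}

\section{Introduction}

How to control inventories in a network of stocking points is one of the oldest questions in inventory theory. Items are purchased, shipped, and assembled into other items, each step takes time, and customers wait when stock runs out. The manager decides how much to release at each step and which use receives a scarce item, with the aim of minimizing holding and backlog costs.

Optimal policies are known for serial systems \cite{CS} and pure assembly systems \cite{Rosling}, where no item has two uses. Once an item must be allocated, the optimal decision may depend on every order in transit. For distribution systems the classical remedy is to allow negative shipments, which yields lower bounds and heuristics \cite{FZ,DK}. Worst-case guarantees have taken the form of constant factors for particular structures. Examples are $1.8$ for the one-period ATO problem \cite{DPW}, $1.618$ for base stock policies in fulfillment networks under a cost condition \cite{DM}, and $5/2$ for echelon $(s,S)$ policies in one-warehouse multi-retailer systems \cite{Hu}. Some of these models have features that ours lacks.

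Our starting point is the work of Reiman, Wan, and Wang \cite{RWW}, which builds on \cite{RW12,RW15}. For ATO systems with a general Bill of Materials (BOM) and general deterministic lead times, they construct a policy that is asymptotically optimal as the longest lead time grows. The policy repeatedly solves a multi-stage stochastic program (SP). Its scenario tree grows with the lead times, and grows exponentially with the numbers of products and distinct lead times. The authors identify this computation as the obstacle that remains. Their result also leaves open what can be guaranteed for a given system, and what can be done when there is more than one level of stock.

In this paper we address all three questions. Let $N$ measure the size of the system, let $\kappa$ bound the cost ratios and the material content of one order, and let $\Delta$ bound the number of uses of an item. Section \ref{sec:model} gives the definitions. None of these parameters grows with the lead times or the scale of demand. We compute a policy whose expected cost is at most $1+\eps$ times the optimum:
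\begin{itemize}
\item for every ATO system, in time $\exp(O(\eps^{-1}\log^2(N/\eps)))$ (Theorem \ref{thm:ato});
\item for every acyclic network that meets a mild volume condition, in time $N^{(\kappa/\eps)^{O(1)}\log(2\Delta)}$, which is polynomial for fixed $\eps$, $\kappa$, and $\Delta$ (Theorem \ref{thm:net}).
\end{itemize}
When quantities must be integers, the guarantee has an additional term of $2\kappa^4$ per item. The asymptotic optimality result of \cite{RWW} therefore extends, for bounded order sizes, to all acyclic networks (Corollary \ref{cor:asym}). We know of no earlier approximation scheme for dynamic ATO systems or for stochastic networks that combine assembly with distribution.

The analysis has four steps, patterned on the framework in \cite{RW15,RWW}. We describe each step together with the earlier work it draws on.

\begin{itemize}
\item[] \emph{Step 1: formulate a proxy model that bounds the optimal cost from below.}

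The SP in \cite{RW12,RWW} optimizes the cost at a single instant, ignoring that past decisions cannot be undone. We use an SP over a cycle of review periods that charges for undoing them. It approximates the optimal cost at every demand volume, and its number of stages does not grow with the lead times.

\item[] \emph{Step 2: solve the proxy model.}

We restrict decisions to polynomials of past demand and fit the coefficients by stochastic subgradient descent. Polynomial decision rules were proposed in \cite{BIP,BK}. The question left to us is what degree is needed. Recent recursive gradient methods \cite{CCG,ZJ} solve multi-stage programs to an additive error $\eps$ per stage with work $\exp(\mathrm{poly}(1/\eps))$, when decision ranges and Lipschitz constants are of order one. They do not directly give a relative guarantee here, since decisions range over the lead time demand while the optimal cost is of the order of its square root.

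\item[] \emph{Step 3: turn the solution into an inventory policy.}

As in \cite{RWW}, the policy follows moving targets for inventory positions and backlogs. We show that any solution of our SP can be followed at essentially its SP cost. No stability analysis of optimal solutions is required, and nothing is re-solved over time.

\item[] \emph{Step 4: prove that the policy is near optimal.}

The main idea is to delete each customer order with a small probability, apply a plan that is good for the remaining orders, average over the deletions, and scale the result back up. The new plan serves the true demand at almost the same cost, and its polynomial expansion decays geometrically. The action of thinning on Poisson polynomials is classical \cite{LP}, and the link between noise and low-degree approximation is familiar from learning theory \cite{KOS}. What we add is that the homogeneity of the inventory problem makes the loss a small \emph{relative} error in any dimension. We also bound the size of near-optimal plans, which is needed to truncate the expansion.
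\end{itemize}

Section \ref{sec:model} defines the problem. Section \ref{sec:sp} formulates the SP, and Section \ref{sec:policy} presents the policy. Section \ref{sec:main} states the main results and reduces them to a condition on polynomial plans. Section \ref{sec:suff} verifies that condition using bounds proved in Section \ref{sec:bounds}. Section \ref{sec:concl} concludes. Proofs of the lemmas and of Theorem \ref{thm:lower} are in Appendix A.

We write $x^+=\max(x,0)$, $x^-=\max(-x,0)$, and $\|Z\|_2=(\E Z^2)^{1/2}$. The indicator function is $\one\{\cdot\}$. Constants in $O(\cdot)$ are absolute.

\section{Problem Formulation}\label{sec:model}

\subsection{The System}

There are $n$ items, and the same good at two locations counts as two items. Starting one unit of item $k$ consumes $a_{jk}$ units of item $j$. The $a_{jk}$ are non-negative integers, with $a_{jk}=0$ for $j\ge k$. An item with no inputs is bought from an outside supplier.

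An item that is an input to another item is a \emph{component}. A unit of component $j$ enters stock $L_j\ge0$ time units after it is started. The other items are \emph{products}. Starting a product means delivering it to a customer, and $L_j=0$ for products. A finished good stocked at a retailer is thus a component, with a product attached to represent its sale. An \emph{ATO system} is a network in which all components are bought from outside. Let $L=\max_jL_j$ and assume $L>0$.

Orders of types $r=1,\dots,q$ arrive according to independent Poisson processes $\mathcal N_r(t)$ with rates $\lambda_r>0$. A type $r$ order asks for $g_{jr}\in\mathbb Z_+$ units of each product $j$. For components, define $g_{jr}=\sum_ka_{jk}g_{kr}$ recursively. The total requirement for item $j$ and its rate are
\[
D_j(t)=\sum_rg_{jr}\mathcal N_r(t),\qquad \mu_j=\sum_rg_{jr}\lambda_r .
\]
We assume $\mu_j>0$ for all $j$. For ATO systems this is the model of \cite{RWW}, with finitely many possible order vectors.

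\subsection{The Inventory Control Problem}

The system is empty at time $0$. A policy specifies $R_j(t)$, the amount of item $j$ started by time $t$. These processes must be non-decreasing, right-continuous, non-anticipating, and zero for $t<0$. They must keep the inventory and backlog levels
\begin{equation}\label{eq:X}
X_j(t)=\begin{cases}R_j(t-L_j)-\sum_ka_{jk}R_k(t),&j\text{ a component},\\ D_j(t)-R_j(t),&j\text{ a product},\end{cases}
\end{equation}
non-negative. Let $c_j>0$ be the unit holding cost of a component or the unit backlog cost of a product, scaled so that $\min_jc_j=1$. The cost of a policy is
\[
\C=\limsup_{H\to\infty}\frac1H\int_0^H\sum_jc_j\E X_j(t)\,dt .
\]
We do not charge for units in transit, since that unavoidable cost would only make a relative guarantee easier to meet. Let $\C^*$ be the infimum of $\C$ over real-valued policies and $\C^*_{\mathbb Z}\ge\C^*$ the infimum over integer-valued ones.

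\subsection{Additional Parameters, Processes, and Relationships}

Let $\kappa\ge2$ satisfy $c_j\le\kappa$ for all $j$ and $\sum_jg_{jr}\le\kappa$ for all $r$. Define
\[
\Delta=\max_j\sum_ka_{jk},\qquad N=\max\Big\{n,\ q,\ \kappa,\ \frac{\lambda_{\max}}{\lambda_{\min}},\ \frac1{\lambda_{\min}L}\Big\},
\]
\[
W=\sum_j\min\big(\mu_jL_j,\sqrt{\mu_jL_j}\big),\qquad V=\sum_j\big(1+\sqrt{\mu_jL_j}\big)\le 2n+W .
\]
Let $G=(I-A)^{-1}$, where $A=(a_{jk})$. Then $G_{jk}$ is the amount of item $j$ embodied in one unit of item $k$. We have $g_{jr}\ge G_{jk}g_{kr}$, and each $k$ has $g_{kr}\ge1$ for some $r$. Hence
\begin{equation}\label{eq:kappa}
1+\sum_ja_{jk}\le\sum_jG_{jk}\le\kappa .
\end{equation}
It follows that a chain in the BOM has at most $\kappa$ items and that $\Delta\le n\kappa$. Also $\mu_jt\le\operatorname{Var}D_j(t)\le\kappa\mu_jt$.

Define the mean echelon pipelines $m_j=\mu_jL_j+\sum_ka_{jk}m_k$. The centered echelon inventory positions and the centered lead time demands are
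\[
Y_j(t)=R_j(t)-D_j(t)-m_j,\qquad \xi_j(t)=D_j(t)-D_j(t-L_j)-\mu_jL_j .
\]
By (\ref{eq:X}), $X_j=-Y_j$ for a product, while for a component
\begin{equation}\label{eq:XY}
X_j(t)=Y_j(t-L_j)-\sum_ka_{jk}Y_k(t)-\xi_j(t),\qquad t\ge L_j .
\end{equation}

\begin{lemma}[see Appendix A for the proof]\label{lem:prior}
Take a policy with finite cost $\C$, and numbers $H,\eps'>0$. There are numbers $\bar x_j$ with $\sum_jc_j\bar x_j\le\C+\eps'$, and a random time $t_0\ge L$ independent of the demand and the policy, such that
\[
\E X_j(t_0+t)\le\bar x_j,\qquad \E|Y_j(t_0+t)|\le\sum_kG_{jk}\bar x_k,\qquad -L\le t\le H .
\]
Moreover, $W\le4\kappa^2\C^*$.
\end{lemma}

Fix an accuracy $\eps\in(0,1]$. The symbol $\Pi$ stands for a factor of the form $(N/\eps)^{O(1)}$, which may change from line to line. The numbers $\lambda_rL$ and $\mu_jL$ are all at least $1/N$ and are within a factor $\Pi$ of each other. Some item has $L_j=L$, so $V\le\Pi W$ and
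\begin{equation}\label{eq:scales}
V^2/\Pi\le\lambda_rL,\ \mu_jL\le\Pi V^2,\qquad 1\le V\le\Pi\,\C^* .
\end{equation}

\section{Stochastic Program}\label{sec:sp}

\subsection{Previous Result}

In an ATO system, (\ref{eq:XY}) shows that the cost at time $t$ depends on one decision per item, namely $Y_j(t-L_j)$. Optimizing these decisions for a single $t$ gives the SP of \cite{RW12,RWW}. That SP drops the requirement that $R_j$ be non-decreasing, which is harmless only in the limit of long lead times. In a general network there is a second difficulty. When two items are joined by paths with different total lead times, (\ref{eq:XY}) links the decisions for different values of $t$. We therefore keep a whole time interval in the SP.

\subsection{New Development}

Let $1/\delta$ be an integer with $\delta\le(\eps/N)^{c_0}$. The factors $\Pi$ below never depend on $\delta$, and only finitely many occur. We take the absolute constant $c_0$ large enough that $\Pi\delta\le1$ for all of them. A quantity is \emph{negligible} if it is at most $\Pi\delta V$. Set
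\[
\ell=\delta^{-3},\quad \tau=L/\ell,\quad \ell_j=\lfloor L_j/\tau\rfloor,\quad T=\delta^{-7},\quad M=V/\delta,\quad P=3\kappa^4 .
\]
A cycle consists of $T$ review periods of length $\tau$. The number $M$ caps the inventory positions, and $P$ is a penalty rate.

We define the SP at each \emph{volume} $\rho\in[1/2,1]$, meaning that all order rates are multiplied by $\rho$. The parameters above, including $\mu_j$ and $V$, keep their values at $\rho=1$. The order counts $K_r[i]$, $i\ge1$, are independent Poisson variables with means $\rho\lambda_r\tau$. Let
\[
D_j(u,i]=\sum_{\max(u,0)<i'\le i}\ \sum_rg_{jr}K_r[i'],\qquad \xi_j[i]=D_j(i-\ell_j,i]-\E D_j(i-\ell_j,i] .
\]
An index $i$ is \emph{active} if $1\le i<T-\ell$. A \emph{plan} is a family of integrable variables $y_j[i]$, where $y_j[i]$ is a function of $K[1],\dots,K[i]$ and is zero unless $i$ is active. A plan determines
\begin{align*}
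x_j[i]&=\begin{cases}y_j[i-\ell_j]-\sum_ka_{jk}y_k[i]-\xi_j[i],&j\text{ a component},\\-y_j[i],&j\text{ a product},\end{cases}\\
z_j[i]&=D_j(0,i]+y_j[i],\\
o_j[i]&=\max\{\rho M,z_j[0],\dots,z_j[i]\}-z_j[i],\\
v_j[i]&=x_j[i]^-+o_j[i]+(y_j[i]-\rho M)^++\big|y_j[i]-y_j[i-1]\big| .
\end{align*}
The variables $y$, $x$, and $z$ correspond to $Y$, $X$, and $R$. The \emph{overshoot} $o_j[i]$ is the amount the plan would have to take back, and the entry $\rho M$ in it allows for releases made in earlier cycles. The violation $v_j[i]$ also charges for negative levels, for exceeding the cap, and for moving a target. The last charge pays for rounding the lead times.

Write $\av{Z}=T^{-1}\sum_{i=0}^{T-1}\E Z[i]$. The SP is to minimize
\begin{equation}\label{eq:F}
F_\rho(y)=\E f(y,K,\rho),\qquad f=\frac1T\sum_{i=0}^{T-1}\sum_j\big(c_jx_j[i]^++Pv_j[i]\big).
\end{equation}

We will use three elementary facts. First, every term of $f$ is convex and positively homogeneous in $(y,K,\rho)$ jointly. Second, by (\ref{eq:kappa}), each variable $y_k[i]$ enters the $x$'s with total absolute coefficient at most $\kappa$, so $f$ is $P(\kappa+4)$-Lipschitz in each $y_k[i]$. Third, for $a\ge0$ and $u\ge0$,
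\begin{equation}\label{eq:wald}
\E\,\#\{i\ge u:D_j(u,i]<a\}\le1+\frac{a+\kappa}{\rho\mu_j\tau}.
\end{equation}
To see this, note that the demand process has jumps of at most $\kappa$. By Wald's identity, the mean time for it to grow by $a$ is at most $(a+\kappa)/(\rho\mu_j)$.

The next lemma shows that restarting the cycle costs little. Let $o^\circ_j[i]=\max_{1\le u\le i}z_j[u]-z_j[i]$ for active $i$, and $o^\circ_j[i]=0$ otherwise.

\begin{lemma}[see Appendix A for the proof]\label{lem:restart}
If a plan satisfies $y_j\le M/2$, $z_j\ge-M$, and $\av{|y_j|}\le\Pi V$, then $\av{o_j}\le\langle o^\circ_j\rangle+\Pi\delta V$.
\end{lemma}

Let $\C^*_\rho$ be the optimal cost of the network with order rates $\rho\lambda_r$, so that $\C_1^*=\C^*$. A good policy for that network gives a good plan.

\begin{theorem}[see Appendix A for the proof]\label{thm:lower}
If $\C^*_\rho\le\C^*$, there is a plan at volume $\rho$ such that
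\begin{enumerate}
\item[(a)] $\sum_jc_j\langle x_j^+\rangle\le\C^*+\Pi\delta V$, while $\langle x_j^-\rangle$ and $\av{|y_j[i]-y_j[i-1]|}$ are negligible;
\item[(b)] $\sum_j\av{|y_j|}\le\kappa\,\C^*+\Pi\delta V$;
\item[(c)] over the active indices, each $z_j[i]$ is non-decreasing and at least $-M$.
\end{enumerate}
\end{theorem}

\section{Inventory Policy}\label{sec:policy}

\subsection{General Idea}

A plan at volume $1$ gives a target for each inventory position at each review. We convert the targets into a non-decreasing release schedule and follow it as closely as the available stock permits. Goods move in multiples of a lot size $\gamma$, where $1/\gamma$ is a positive integer. Taking $\gamma=1$ gives an integer-valued policy.

\subsection{Specific Policy Procedure}

Reviews take place at times $i\tau$, $i=0,1,\dots$. At review $i$, let $y_j[i]$ be the value of the plan at index $i\bmod T$, evaluated on the order counts of the current cycle. We extend $x$, $\xi$, $o$, and $v$ to all reviews in the same way.

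\begin{enumerate}
\item \emph{Replenishment schedule.} At review $i$, compute
\[
Z_j[i]=\max_{0\le u\le i}\big\{D_j(u\tau)+m_j+\min(y_j[u],M)\big\},\qquad Z_j[-1]=Z_j[0].
\]
For $t=(i+\theta)\tau$ with $0\le\theta<1$, let $\hat R_j(t)$ be $(1-\theta)Z_j[i-1]+\theta Z_j[i]+\mu_j\tau$, rounded down to a multiple of $\gamma$. For a product, replace this value by $D_j(t)$ if that is smaller. Let $\hat R_j(t)=0$ for $t<0$.
\item \emph{Allocation.} Whenever $\hat R$ changes or a unit enters stock, go through $k=1,\dots,n$ in order. Raise $R_k$ by the largest multiple of $\gamma$ that keeps $R_k\le\hat R_k$ and all stocks non-negative.
\end{enumerate}
The schedule is non-decreasing and non-anticipating, and finitely many lots move in any bounded interval. The procedure therefore defines a feasible policy.

\subsection{Cost of the Policy}

\begin{theorem}\label{thm:policy}
For every plan $y$ at volume $1$, the policy has cost $\C\le F_1(y)+2\kappa^4n\gamma+\Pi\delta V$.
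\end{theorem}

\begin{proof}
We first compare the policy with its schedule. Define $\hat X_j$ by (\ref{eq:X}) with $\hat R$ in place of $R$, and let $\sigma_k=\hat R_k-R_k\ge0$. Then $X_j=\hat X_j+\sigma_j$ for a product, and for a component
\begin{equation}\label{eq:slip}
X_j(t)=\hat X_j(t)-\sigma_j(t-L_j)+\sum_ka_{jk}\sigma_k(t).
\end{equation}
Call component $j$ exhausted if $X_j(t)<\kappa\gamma$. If $\sigma_k(t)>0$, some input of $k$ was exhausted when $k$ was last processed. It is still exhausted, because inputs are processed before $k$.

Let $\omega_j\le\kappa$ be the number of items in a longest chain from $j$ to a product, so that $\omega_k\le\omega_j-1$ whenever $a_{jk}>0$. By (\ref{eq:slip}),
\[
\sum_k\omega_k\sigma_k(t)\le\sum_{j\text{ exhausted}}(\omega_j-1)\sum_ka_{jk}\sigma_k(t)
\le\sum_j(\omega_j-1)\sigma_j(t-L_j)+\kappa\sum_j\big(\hat X_j(t)^-+\kappa\gamma\big).
\]
Integrate over $[0,H]$ and use $\int_0^H\sigma_j(t-L_j)\,dt\le\int_0^H\sigma_j(t)\,dt$. This gives $\int_0^H\sum_k\sigma_k\le\kappa\int_0^H\sum_j(\hat X_j^-+\kappa\gamma)$. By (\ref{eq:kappa}) and (\ref{eq:slip}), $\sum_jc_jX_j\le\sum_jc_j\hat X_j^++\kappa^2\sum_k\sigma_k$. Hence
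\begin{equation}\label{eq:track}
\C\le\limsup_{H\to\infty}\frac1H\int_0^H\sum_j\E\big[c_j\hat X_j(t)^++\kappa^3\hat X_j(t)^-\big]dt+\kappa^4n\gamma .
\end{equation}

Next we compare the schedule with the plan. If the current cycle began at time $t'$, the terms of $Z_j[i]$ from earlier cycles are at most $D_j(t')+m_j+M$. Therefore
\[
-(y_j[i]-M)^+\le Z_j[i]-D_j(i\tau)-m_j-y_j[i]\le o_j[i].
\]
For $t=(i+\theta)\tau\ge\tau$, the deviation $e_j(t)=\hat R_j(t)-D_j(t)-m_j-y_j[i]$ thus satisfies
\begin{equation}\label{eq:dev}
|e_j(t)|\le v_j[i-1]+v_j[i]+\gamma+\big|(1-\theta)D_j((i-1)\tau)+\theta D_j(i\tau)+\mu_j\tau-D_j(t)\big| .
\end{equation}
Capping a product at $D_j(t)$ replaces $e_j$ by $\min(e_j,-y_j[i])$. This preserves (\ref{eq:dev}), since $y_j[i]^+\le v_j[i]$ for a product. The variable inside the last absolute value has mean zero and variance at most $2\kappa\mu_j\tau$. Its mean absolute value is negligible by (\ref{eq:scales}).

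For a product, $\hat X_j(t)-x_j[i]=-e_j(t)$. For a component and $t\ge L+\tau$,
\[
\hat X_j(t)-x_j[i]=e_j(t-L_j)-\sum_ka_{jk}e_k(t)+\big(y_j[i']-y_j[i-\ell_j]\big)-\big(\xi_j(t)-\xi_j[i]\big),
\]
where $i'$ is $i-\ell_j$ or $i-\ell_j-1$. This also holds at the start of a cycle, because the plan vanishes at the last $\ell$ reviews of the previous one. The quantity $\E|\xi_j(t)-\xi_j[i]|$ is at most $\Pi V$ in the first $\ell$ periods of a cycle and at most $2\sqrt{\kappa\mu_j\tau}$ in the others, so its time average is negligible.

The long-run average of $\sum_j\E|\hat X_j-x_j|$ is therefore at most $(2\kappa+1)\sum_j\av{v_j}+\kappa n\gamma+\Pi\delta V$. The integrand in (\ref{eq:track}) is $\kappa^3$-Lipschitz in each $\hat X_j$. Since $x_j^-\le v_j$ and $\kappa^3(2\kappa+2)\le P$, the theorem follows.
\end{proof}

Applying Theorem \ref{thm:policy} and Lemma \ref{lem:restart} to the plan $y=0$ gives
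\begin{equation}\label{eq:upper}
\C^*\le\kappa^{O(1)}V .
\end{equation}

\subsection{Polynomial Plans}

For $d\ge1$, let $\mathcal P_d$ be the set of plans at volume $1$ in which every $y_j[i]$ is a polynomial of total degree at most $d$ in the counts, with $\|y_j[i]\|_2\le T^2V$. We measure time by the number of real arithmetic operations, counting a square root or a Poisson sample as one operation.

\begin{lemma}[see Appendix A for the proof]\label{lem:sgd}
A randomized algorithm finds, in time $(N/\delta)^{O(d)}$, a plan in $\mathcal P_d$ whose objective value $F_1$ has expectation at most $\min_{y\in\mathcal P_d}F_1(y)+\delta V$.
\end{lemma}

We call the policy built from this plan the \emph{degree-$d$ policy}. Its coefficients are computed once. A review only requires evaluating $n$ polynomials, which also takes time $(N/\delta)^{O(d)}$, and an allocation pass takes time $O(n^2)$.

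\section{Near Optimality}\label{sec:main}

\subsection{Main Results}

The guarantee we seek is
\begin{equation}\label{eq:goal}
\E[\C]\le(1+\eps)\,\C^*+2\kappa^4n\gamma\qquad\text{for every lot size }\gamma,
\end{equation}
where the expectation is over the randomness of the algorithm. For divisible goods, (\ref{eq:scales}) shows that a lot size $\gamma=1/\Pi$ gives $\E[\C]\le(1+2\eps)\C^*$. For integer quantities, $\gamma=1$ gives $\E[\C]\le(1+\eps)\C^*_{\mathbb Z}+2\kappa^4n$.

\begin{theorem}\label{thm:ato}
For every ATO system, the degree-$d$ policy satisfies (\ref{eq:goal}) with $d=O(\eps^{-1}\log(N/\eps))$. It is computed in time $\exp(O(\eps^{-1}\log^2(N/\eps)))$.
\end{theorem}

\begin{theorem}\label{thm:net}
For every network with $W\ge n/\kappa$, the degree-$d$ policy satisfies (\ref{eq:goal}) with $d=\kappa^{O(1)}\eps^{-2}\log(2\Delta/\eps)$. It is computed in time $N^{(\kappa/\eps)^{O(1)}\log(2\Delta)}$.
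\end{theorem}

The condition $W\ge n/\kappa$ holds, for example, if a fraction $1/\kappa$ of the items have a mean lead time demand of at least one unit. The degree in Theorem \ref{thm:net} does not depend on the number of items, the lead times, or the demand rates.

\begin{corollary}\label{cor:asym}
Fix any acyclic BOM, costs, and demand process. Let $L\to\infty$, with the other lead times varying arbitrarily. There are integer-valued polynomial policies with $\E[\C]/\C^*_{\mathbb Z}\to1$, whose computing time grows as slowly with $L$ as we wish.
\end{corollary}

\begin{proof}
The parameters $N$, $\kappa$, and $\Delta$ stay bounded, and $W\ge\sqrt{\lambda_{\min}L}$ for large $L$. Theorem \ref{thm:net} and Lemma \ref{lem:prior} bound the ratio by $1+\eps+8\kappa^6n/W$, in a time that depends only on $\eps$. Let $\eps$ tend to zero slowly.
\end{proof}

\subsection{A Sufficient Condition}

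Suppose that
\begin{equation}\label{eq:suff}
\min_{y\in\mathcal P_d}F_1(y)\le(1+\eps/2)\,\C^*+\Pi\delta V .
\end{equation}
By (\ref{eq:scales}) and the choice of $c_0$, the negligible terms in (\ref{eq:suff}), Theorem \ref{thm:policy}, and Lemma \ref{lem:sgd} add up to at most $\eps\C^*/2$. So (\ref{eq:goal}) holds, in time $(N/\delta)^{O(d)}$. It remains to prove (\ref{eq:suff}) for suitable $\delta$ and $d$.

\section{Proof of the Sufficient Condition}\label{sec:suff}

We start from a good plan at a volume $\rho$ slightly below $1$. Section \ref{subsec:thin} converts it into a plan at volume $1$ that is close to a polynomial. Sections \ref{subsec:ato} and \ref{subsec:net} show that the polynomial is itself a good plan. They use the starting plans of Theorems \ref{thm:l2} and \ref{thm:clip}, whose proofs do not depend on this section.

\subsection{Thinning}\label{subsec:thin}

\begin{theorem}\label{thm:thin}
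Let $y$ be a square-integrable plan at volume $\rho$. Let $K$ be the counts at volume $1$, and let $K'$ be the counts left when each order is kept independently with probability $\rho$. Then
\[
\tilde y=\rho^{-1}\,\E[\,y(K')\mid K\,]
\]
is a plan at volume $1$ with $F_1(\tilde y)\le F_\rho(y)/\rho$. The same inequality holds for each term of (\ref{eq:F}) separately. The orthogonal projection $p_j[i]$ of $\tilde y_j[i]$ onto the polynomials of degree at most $d$ in $K[1],\dots,K[i]$ satisfies
\begin{equation}\label{eq:tail}
\|p_j[i]-\tilde y_j[i]\|_2\le\rho^{(d-1)/2}\,\|y_j[i]\|_2 .
\end{equation}
\end{theorem}

\begin{proof}
The counts $K'$ have the law of volume $\rho$, and $\E[K'\mid K]=\rho K$. Periods are thinned independently, so $\tilde y[i]$ depends only on $K[1],\dots,K[i]$. By homogeneity and Jensen's inequality,
\[
f(\tilde y,K,1)=\rho^{-1}f\big(\E[y\mid K],\,\E[K'\mid K],\,\rho\big)\le\rho^{-1}\,\E[f(y,K',\rho)\mid K].
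\]
The same argument applies to each term. Taking expectations proves the first two claims.

For a Poisson variable $\zeta$ with mean $\nu$, the normalized Charlier polynomials $\psi_k(\cdot\,;\nu)$ have degree $k$, form an orthonormal basis of the square-integrable functions of $\zeta$, and are given by
\[
(1+t)^\zeta e^{-\nu t}=\sum_{k\ge0}t^k\sqrt{\nu^k/k!}\;\psi_k(\zeta;\nu).
\]
If $\zeta'$ is the thinning of $\zeta$, then $\E[(1+t)^{\zeta'}e^{-\rho\nu t}\mid\zeta]=(1+\rho t)^\zeta e^{-\nu\rho t}$. Comparing coefficients gives
\[
\E[\psi_k(\zeta';\rho\nu)\mid\zeta]=\rho^{k/2}\psi_k(\zeta;\nu).
\]
Expand $y_j[i]$ and $\tilde y_j[i]$ in products of these polynomials, each at its own volume. A coefficient of total degree $k$ in $\tilde y_j[i]$ is $\rho^{k/2-1}$ times the corresponding coefficient in $y_j[i]$. Summing squares over $k\ge d+1$ gives (\ref{eq:tail}).
\end{proof}

\subsection{ATO Systems: Proof of Theorem \ref{thm:ato}}\label{subsec:ato}

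Take $\rho=1-\eps/4$ and $1/\delta=\lceil(N/\eps)^{c_0}\rceil$. Theorem \ref{thm:l2} provides a plan with $F_\rho(y)\le\C^*+\Pi\delta V$ and $\|y_j[i]\|_2\le T^2V/2$. Apply Theorem \ref{thm:thin} to it. Since $\|p_j[i]\|_2\le\|\tilde y_j[i]\|_2\le T^2V$, we have $p\in\mathcal P_d$. By (\ref{eq:tail}) and the Lipschitz property of $f$,
\[
F_1(p)\le F_\rho(y)/\rho+P(\kappa+4)\,nT\cdot\rho^{(d-1)/2}\,T^2V .
\]
The last term is at most $\delta V$ for some $d=O(\eps^{-1}\log(N/\eps))$. As $1/\rho\le1+\eps/2$, this proves (\ref{eq:suff}). The time $(N/\delta)^{O(d)}$ is as stated. \qed

\subsection{General Networks: Proof of Theorem \ref{thm:net}}\label{subsec:net}

The bound just used loses a factor $T$, because one error in a target enters the overshoot at all later reviews. To make $d$ independent of $N$, we use the fact that demand works off an overshoot, and we revise each item's schedule only as often as its own scale requires.

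Let $1/\alpha=\lceil\kappa^{c_1}/\eps\rceil$, where $c_1\ge2$ is an absolute constant chosen below. Set
\begin{equation}\label{eq:par}
\rho=1-\alpha,\qquad\Gamma=2(\Delta+\kappa),\qquad Q=\Gamma^3/\alpha^2,\qquad S=Q^{1/\alpha},
\end{equation}
and $1/\delta=\lceil\max\{(N/\eps)^{c_0},4S\}\rceil$. Theorem \ref{thm:clip} provides weights $s_j\ge1$ with $\sum_js_j\le2V$, and a plan at volume $\rho$. Applying Theorem \ref{thm:thin} to that plan and using (\ref{eq:upper}), we obtain $\tilde y$ with
\begin{equation}\label{eq:start}
|\tilde y_j|\le B_j:=2Ss_j,\qquad\av{o_j}\le6\kappa\alpha+\Pi\delta V,\qquad F_1(\tilde y)\le\C^*+\kappa^{O(1)}\alpha V+\Pi\delta V .
\end{equation}
In this subsection $o$ and $z$ refer to $\tilde y$. By (\ref{eq:tail}), for some $d=O(\alpha^{-1}\log(S/\alpha))$ the error $e=p-\tilde y$ satisfies $\|e_j[i]\|_2\le\eta B_j$, where $\eta=\alpha^2/S^2$.

Fix an item and drop its subscript. Let $b=\lceil\alpha s/(\mu\tau)\rceil$, and choose a phase uniformly from $\{0,\dots,b-1\}$. The integers congruent to the phase modulo $b$ are the \emph{update indices}. Let $u(i)$ be the last update index not exceeding $i$. Define
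\[
p'[i]=p[u(i)]-D(u(i),i]\quad\text{for active }i,\qquad p'[i]=0\quad\text{otherwise}.
\]
Thus $D(0,i]+p'[i]=z[u(i)]+e[u(i)]$ for active $i$, where $z[u]=e[u]=0$ for $u\le0$. The variable $p'[i]$ has degree at most $d$ and norm at most $B+\alpha s+\sqrt{\kappa\alpha s}$. Since $B\le M$, the plan $p'$ lies in $\mathcal P_d$ for every choice of phases. The averages below include the phases.

\emph{Distance from $\tilde y$.} For $u\le i$ we have $z[u]-z[i]\le o[i]$, and hence $|z[i]-z[u]|\le z[i]-z[u]+2o[i]$. The lag $i-u(i)$ is uniform on $\{0,\dots,b-1\}$. For each such lag $k$, the sum defining $\av{z[i]-z[i-k]}$ telescopes, and
\[
\av{z[i]-z[i-k]}\le k(\mu\tau+B/T)\le2k\mu\tau\le2\alpha s .
\]
Here we used $B\le M\le\mu\tau T$, which follows from (\ref{eq:scales}). Since $\eta B\le\alpha s$,
\begin{equation}\label{eq:close}
\av{|p'-\tilde y|}\le3\alpha s+2\av{o}.
\end{equation}

\emph{Overshoot.} Let $\hat z[i]=\max\{M,z[0],\dots,z[i]\}=z[i]+o[i]$. The overshoot $o'$ of $p'$ satisfies
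\begin{equation}\label{eq:over}
o'[i]\le o[i]+|p'[i]-\tilde y[i]|+\sum_{u}\big(z[u]+e[u]-\hat z[i]\big)^+,
\end{equation}
where the sum is over update indices $u\in[1,i]$. Since $\hat z[i]\ge z[u]$, a term of the sum is at most $|e[u]|$. Since $\hat z[i]\ge z[i]$, it vanishes unless $D(u,i]<|e[u]|+2B$. The demand after $u$ is independent of $e[u]$, and $u$ is an update index with probability $1/b$. By (\ref{eq:wald}), the average of the sum is at most
\[
\max_u\frac1b\,\E\Big[|e[u]|\Big(1+\frac{|e[u]|+2B+\kappa}{\mu\tau}\Big)\Big]\le\eta B\Big(1+\frac{3B+\kappa}{\alpha s}\Big)\le16\kappa\alpha s .
\]

\emph{Conclusion.} In passing from $\tilde y$ to $p'$, the terms of $F_1$ other than the overshoot change by at most $P(\kappa+3)\sum_j\langle|p'_j-\tilde y_j|\rangle$. Combine this with (\ref{eq:start})--(\ref{eq:over}), $\sum_js_j\le2V$, and $n\le V$. For some choice of phases,
\[
F_1(p')\le\C^*+\kappa^{O(1)}\alpha V+\Pi\delta V,
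\]
where the exponent of $\kappa$ does not depend on $c_1$. The assumption $W\ge n/\kappa$ and Lemma \ref{lem:prior} give $V\le(2\kappa+1)W\le12\kappa^3\C^*$. So (\ref{eq:suff}) holds when $c_1$ is large enough.

Finally, $d=O(\alpha^{-2}\log(\Gamma/\alpha))$. Since $\Delta\le N^2$, we have $\log(1/\delta)\le(\kappa/\eps)^{O(1)}\log N$. These bounds give the stated degree and time. \qed

\section{Boundedness of SP Solutions}\label{sec:bounds}

The cost controls only the first moment of a plan, whereas (\ref{eq:tail}) requires a second moment. We close this gap by a martingale argument for ATO systems and by truncation for general networks.

\subsection{ATO Systems}

\begin{theorem}\label{thm:l2}
For an ATO system and any $\rho\in[1/2,1]$, there is a plan at volume $\rho$ with $F_\rho(y)\le\C^*+\Pi\delta V$ and $\|y_j[i]\|_2\le T^2V/2$ for all $i$ and $j$.
\end{theorem}

\begin{proof}
We first show that $\C^*_\rho\le\C^*$. Take any policy and postpone each purchase of component $j$ by $(1-\rho)L_j$. This gives a policy with the same cost for the system with lead times $\rho L_j$. Stretching time by the factor $1/\rho$ turns that system into the one with lead times $L_j$ and rates $\rho\lambda_r$, and leaves average costs unchanged.

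Now take the plan of Theorem \ref{thm:lower}. Replace $y_j$ by $\min(y_j,0)$ for products. The average change is $\langle x_j^-\rangle$, which is negligible. Then replace $y_j$ by $\min(y_j,M/2)$ for components. This does not increase $x_j$, and it leaves $x_j$ at least as large as the minimum of its old value and $M/2-\xi_j$. The added shortage is negligible, because $\E(\xi_j-M/2)^+\le\E\xi_j^2/(2M)$. Neither replacement increases $|y_j|$ or $|y_j[i]-y_j[i-1]|$, and both preserve property (c). The cap terms now vanish, and Lemma \ref{lem:restart} applies with $o^\circ=0$. Hence
\[
\inf F_\rho\le\C^*+\Pi\delta V\le\Pi V .
\]

It remains to bound a minimizer. Solve the definition of $x_j[i+\ell_j]$ for $y_j[i]$, sum over active $i$, and apply (\ref{eq:kappa}). On every sample path,
\begin{equation}\label{eq:coercive}
\sum_{i,j}|y_j[i]|\le\kappa\sum_{i,j}\big(|x_j[i]|+|\xi_j[i]|\big)\le\kappa Tf+\kappa\sum_{i,j}|\xi_j[i]| .
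\end{equation}
Define value functions by $J_T=f$ and, for $i=T-1,\dots,1$,
\[
J_i\big(y[1..i-1],K[1..i]\big)=\min_{y[i]}\ \E_{K[i+1]}\,J_{i+1}\big(y[1..i],K[1..i+1]\big),
\]
with $y[i]$ fixed at zero for inactive $i$. The function being minimized is Lipschitz and, by (\ref{eq:coercive}), coercive. So the minima are attained and define an optimal plan $y$.

For fixed decisions, one additional order of type $r$ changes each $x_j[i]$ and $o_j[i]$ by at most $g_{jr}$. Thus $f$ is $2P\kappa$-Lipschitz in each count. Minimization and expectation preserve this property, so it holds for every $J_i$.

Under the optimal plan, $J_i=\E[f\mid K[1..i]]$ is a martingale, and $y[1..i-1]$ does not depend on $K[i]$. By the Efron--Stein inequality \cite{ES}, a function of independent variables that is $\Lambda$-Lipschitz in each has variance at most $\Lambda^2$ times the sum of their variances. Each martingale increment therefore has variance at most $(2P\kappa)^2\sum_r\lambda_r\tau\le\Pi V^2$. Since $\E f\le\Pi V$, we get $\|f\|_2\le\Pi T^{1/2}V$. By (\ref{eq:coercive}), $\|y_j[i]\|_2\le\Pi T^{3/2}V\le T^2V/2$.
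\end{proof}

\subsection{General Networks}

Here the bound must not depend on the size of the network. We truncate each variable at a multiple of a local scale. The multiple is chosen by a pigeonhole argument, in the spirit of the shifting technique of \cite{HM}.

\begin{theorem}\label{thm:clip}
Let $1/\alpha\ge4$ be an integer, let $\rho,\Gamma,Q,S$ be given by (\ref{eq:par}), and let $\delta\le1/(4S)$. There are weights $s_j\ge1$ with $\sum_js_j\le2V$, and a plan at volume $\rho$, such that
\[
|y_j[i]|\le Ss_j,\qquad\av{o_j}\le3\kappa\alpha+\Pi\delta V,\qquad F_\rho(y)\le\C^*+\kappa^{O(1)}\alpha V+\Pi\delta V .
\]
\end{theorem}

\begin{proof}
\emph{Local scales.} Join two items by an edge if one is an input of the other. All degrees in this graph are at most $\Gamma/2$. Let
\[
s_j=\sum_k\Gamma^{-\operatorname{dist}(j,k)}\big(1+\sqrt{\mu_kL_k}\big).
\]
At most $(\Gamma/2)^t$ items lie at distance $t$ from a given item, so $\sum_js_j\le2V$. Adjacent items have weights within a factor $\Gamma$ of each other, and $\|\xi_j[i]\|_2\le\sqrt\kappa\,s_j$.

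\emph{Truncation.} Let $y$ be the plan of Theorem \ref{thm:lower} at volume $1$. By (\ref{eq:upper}), $\bar y:=\sum_j\av{|y_j|}\le\kappa^{O(1)}V$. Some $h\in\{0,\dots,1/\alpha-1\}$ satisfies
\begin{equation}\label{eq:band}
\sum_j\av{|y_j|\,\one\{Q^hs_j<|y_j|\le Q^{h+1}s_j\}}\le\alpha\bar y .
\end{equation}
Let $y'_j[i]$ be $y_j[i]$ truncated to $[-Q^hs_j,Q^hs_j]$. This does not increase $|y_j[i]-y_j[i-1]|$. Also, $z'_j$ is the median of the three sequences $z_j[i]$ and $D_j(0,i]\pm Q^hs_j$, so it is non-decreasing over active indices.

We bound the increase in the terms $c_jx_j^++Px_j^-$, which are non-negative and $P$-Lipschitz. Call $y_k[u]$ large if $|y_k[u]|>Q^{h+1}s_k$. Let $\chi_j[i]$ be the indicator that $x_j[i]$ contains a large variable. By (\ref{eq:kappa}) and (\ref{eq:band}), the total increase where $\chi=0$ is at most $P\kappa\alpha\bar y$. By Markov's inequality and (\ref{eq:kappa}),
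\[
\sum_js_j\av{\chi_j}\le\Gamma\kappa\bar y\,Q^{-h-1}.
\]
We always have $|x'_j[i]|\le(1+\Delta\Gamma)Q^hs_j+|\xi_j[i]|\le\Gamma^2Q^hs_j+|\xi_j[i]|$. Using Cauchy--Schwarz for the noise term, the total increase where $\chi=1$ is at most
\[
P\Big(\frac{\Gamma^3\kappa\bar y}{Q}+\sqrt{2\kappa V\cdot\frac{\Gamma\kappa\bar y}{Q}}\Big)\le\kappa^{O(1)}\alpha V .
\]

\emph{Lowering the volume.} Write the counts at volume $1$ as $K'+K''$, where $K'$ and $K''$ are independent Poisson counts with means $\rho\lambda_r\tau$ and $\alpha\lambda_r\tau$. Let $D'$ and $\xi'$ be the demand and centered demand generated by $K'$. With $\beta=2\alpha/\rho\le3\alpha$, define a plan at volume $\rho$ by
\[
y''=(1-\beta)\,\E[y'\mid K'] .
\]
Then $|y''_j|\le Ss_j\le M/2$ and $x''=(1-\beta)\E[x'\mid K']-\beta\xi'$. By Jensen's inequality, the terms $c_jx_j^++Px_j^-$ increase by at most $P\beta\sqrt\kappa\,V$ in total. The averages of $|y_j|$ and $|y_j[i]-y_j[i-1]|$ do not increase.

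For active $u\le i$, monotonicity of $z'_j$ gives $\E[y'_j[u]-y'_j[i]\mid K']\le D'_j(u,i]+\alpha\mu_j\tau(i-u)$. Hence
\[
z''_j[u]-z''_j[i]\le\beta\Big(\tfrac12\rho\mu_j\tau(i-u)-D'_j(u,i]\Big).
\]
As $u$ decreases from $i$, the expression in parentheses is a random walk. Its steps have mean $-\rho\mu_j\tau/2$ and variance at most $\kappa\rho\mu_j\tau$. Kingman's inequality \cite{Kingman} says that a walk with step mean $-a<0$ and step variance $\sigma^2$ has expected maximum at most $\sigma^2/(2a)$. Thus $\langle o_j^\circ\rangle\le\beta\kappa$ for the plan $y''$, and Lemma \ref{lem:restart} gives the stated bound on $\av{o_j}$. The cap terms vanish. Adding these bounds to those of Theorem \ref{thm:lower}(a), and using $n\le V$, shows that $y''$ is the required plan.
\end{proof}

\section{Conclusion}\label{sec:concl}

The state of a supply network includes every unit in transit, and optimal policies have no known structure once an item has more than one use. We have shown that near-optimal policies do have a simple form. Their inventory position targets are low-degree polynomials of recent demand, fitted once by convex optimization. For ATO systems this replaces the scenario trees of \cite{RWW} with a quasi-polynomial computation, and replaces a limit statement with a guarantee for each system. For multi-echelon networks with bounded $\kappa$ and $\Delta$ that meet the volume condition, it gives a polynomial-time approximation scheme.

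The results have limits. The exponents are large, and we have not tested numerically which degree is needed in practice. The size $N$ contains cost and rate ratios themselves and not their logarithms. We do not know whether the factor $\log(2\Delta)$ can be removed from the exponent, or whether the time can be made polynomial in $1/\eps$. For integer quantities the additive term matters when lead time demands are small. Setup costs, lost sales, and random lead times are outside the model.

Theorem \ref{thm:thin} uses only Poisson arrivals and the convexity and homogeneity of the cost. It may therefore be useful for other dynamic allocation problems with these properties.

\section*{Appendix A: Proofs}

\subsection*{Proof of Lemma \ref{lem:prior}}

Let $t_0$ be uniform on $[L,L+H_0]$, and let $\bar x_j=H_0^{-1}\int_0^{H_0+H+(\kappa+1)L}\E X_j(t)\,dt$. For large $H_0$ we have $\sum_jc_j\bar x_j\le\C+\eps'$. Since $X_j\ge0$, we also have $\E X_j(t_0+t)\le\bar x_j$ for $-L\le t\le H+\kappa L$.

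For a product, $|Y_j|=X_j$. For a component, $\xi_j(t+L_j)$ has mean zero and is independent of $Y_j(t)$. By Jensen's inequality and (\ref{eq:XY}),
\[
\E|Y_j(t)|\le\E|Y_j(t)-\xi_j(t+L_j)|\le\E X_j(t+L_j)+\sum_ka_{jk}\E|Y_k(t+L_j)| .
\]
Shift time by $t_0$ and iterate along chains, which have at most $\kappa$ items. This bounds both the left and the middle expression by $\sum_kG_{jk}\bar x_k$, proving the first claim. The triangle inequality and (\ref{eq:kappa}) then give $\sum_j\E|\xi_j|\le2\kappa(\C+\eps')$.

Let $L_j>0$ and $\nu=\E\xi_j^2\ge\mu_jL_j$. Jumps are at most $\kappa$, so $\E\xi_j^4\le3\nu^2+\kappa^2\nu$. By H\"older's inequality,
\[
\E|\xi_j|\ge\frac{\nu^{3/2}}{(\E\xi_j^4)^{1/2}}\ge\frac{\nu}{\sqrt{3\nu+\kappa^2}}\ge\frac{\min(\nu,\sqrt\nu)}{2\kappa}.
\]
Summing over $j$ gives $W\le4\kappa^2(\C+\eps')$. The policy and $\eps'$ are arbitrary. \qed

\subsection*{Proof of Lemma \ref{lem:restart}}

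At the $\ell+1$ inactive indices $o_j[i]\le M$, and $(\ell+1)M/T$ is negligible. At active indices, $z_j[i]\ge-M$ gives
\[
o_j[i]\le o^\circ_j[i]+2M\,\one\{z_j[i]<M\}.
\]
If $z_j[i]<M$, then either $|y_j[i]|>M/\delta$ or $D_j(0,i]<2M/\delta$. By Markov's inequality, the first event has average probability at most $\Pi\delta^2$. By (\ref{eq:wald}) and (\ref{eq:scales}), the second has average probability at most
\[
\delta^7\Big(1+\frac{2V\delta^{-2}+\kappa}{\rho\mu_jL\delta^3}\Big)\le\Pi\delta^2 .
\]
Multiplying by $2M=2V/\delta$ gives a negligible quantity. \qed

\subsection*{Proof of Theorem \ref{thm:lower}}

We use (\ref{eq:upper}), whose proof does not rely on this theorem. Work in the network with rates $\rho\lambda_r$, with $m_j$, $Y_j$, and $\xi_j(t)$ centered accordingly. Apply Lemma \ref{lem:prior} with $H=T\tau$ to a near-optimal policy, so that $\sum_jc_j\bar x_j\le\C^*+\delta V$. Let $\bar y_j=\sum_kG_{jk}\bar x_k$. Then $\sum_j\bar y_j\le\kappa(\C^*+\delta V)\le\Pi V$.

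Let $t_i=t_0+i\tau$ and $w=\delta^2L=\tau/\delta$. For a process $Z$, let $\bar Z(t)$ be its average over $[t-w,t]$. Define
\[
U_j[i]=\bar R_j(t_i)+\rho\mu_jw/2-m_j-D_j(t_i),\qquad0\le i<T,
\]
and let $K[i]$ count the orders in $(t_{i-1},t_i]$. Each of the following differences has negligible mean absolute value.
\begin{itemize}
\item $U_j[i]-\bar Y_j(t_i)$, since it has mean zero and variance at most $\kappa\mu_jw$.
\item $\bar Y_j(t_0+t)-\bar Y_j(t_0+t')$ for $t,t'\in[0,H]$ with $|t-t'|\le\tau$, since its mean absolute value is at most $2\bar y_j\tau/w=2\delta\bar y_j$.
\item $\bar\xi_j(t_i)-\xi_j[i]$ for $i>\ell$, since it is an average of differences of centered demands over two intervals of length at most $w+\tau$.
\end{itemize}
It follows that $\E|U_j[i]|\le\bar y_j+\Pi\delta V$ and that $\E|U_j[i]-U_j[i-1]|$ is negligible. Averaging (\ref{eq:XY}) shows that, for $i>\ell$, the expression defining $x_j[i]$ with $U$ in place of $y$ differs from $\bar X_j(t_i)$ by a negligible amount in mean. The variable $\bar X_j(t_i)$ is non-negative and has mean at most $\bar x_j$.

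Let $y_j[i]=\E[U_j[i]\mid K]$ for active $i$, and $y_j[i]=0$ otherwise. The counts after period $i$ are independent of $U[i]$ and the earlier counts jointly, so $y$ is a plan. Jensen's inequality gives (b). It also gives the bounds in (a) at every index with $\ell<i<T-\ell$. The other $2\ell+1$ indices contribute at most $\Pi V\ell/T$ to each average, which is negligible.

For (c), the sequence $U_j[i]+D_j(0,i]$ equals $\bar R_j(t_i)-D_j(t_0)$ plus a constant, so it is non-decreasing in $i$. Conditioning on $K$ preserves this. The first term becomes $\E U_j[0]\ge-\Pi V\ge-M$. \qed

\subsection*{Proof of Lemma \ref{lem:sgd}}

Write each $y_j[i]$ in the orthonormal basis of products of Charlier polynomials used in Theorem \ref{thm:thin}. At most $(qT+1)^d$ basis functions have degree at most $d$. In these coordinates $\mathcal P_d$ is a product of Euclidean balls, so projection onto it is a rescaling of each block. It lies within distance $A_1=\sqrt{nT}\,T^2V$ of the origin.

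The function $F_1$ is convex in the coefficients. One sample of $K$ gives an unbiased subgradient in time $(N/\delta)^{O(d)}$. Each coordinate of this subgradient is a basis function times a factor of absolute value at most $P(\kappa+4)$. Its mean squared norm is therefore at most $A_2^2=P^2(\kappa+4)^2nT(qT+1)^d$.

We use the standard bound for projected stochastic subgradient descent \cite{NJLS}. If the method starts at the origin and takes $k$ steps of size $A_1/(A_2\sqrt k)$, the average iterate has an expected optimality gap of at most $A_1A_2/\sqrt k$. Taking $k=\lceil(A_1A_2/(\delta V))^2\rceil=(N/\delta)^{O(d)}$ proves the lemma. \qed

\begin{thebibliography}{99}\small

\bibitem{BK} D. Bampou and D. Kuhn, Scenario-free stochastic programming with polynomial decision rules, \emph{Proc. 50th IEEE Conference on Decision and Control} (2011), 7806--7812.

\bibitem{BIP} D. Bertsimas, D. A. Iancu, and P. A. Parrilo, A hierarchy of near-optimal policies for multistage adaptive optimization, \emph{IEEE Trans. Automat. Control} 56 (2011), 2809--2824.

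\bibitem{CCG} S. Cetin, Y. Chen, and D. A. Goldberg, Online stochastic packing and combinatorial allocation with general correlations, arXiv:2508.13458.

\bibitem{CS} A. J. Clark and H. Scarf, Optimal policies for a multi-echelon inventory problem, \emph{Management Sci.} 6 (1960), 475--490.

\bibitem{DM} L. DeValve and J. Myles, Approximation algorithms for dynamic inventory management on networks, \emph{Management Sci.} 71 (2025), 5893--5909.

\bibitem{DPW} L. DeValve, S. Peke\v{c}, and Y. Wei, A primal-dual approach to analyzing ATO systems, \emph{Management Sci.} 66 (2020), 5389--5407.

\bibitem{DK} E. B. Diks and A. G. de Kok, Optimal control of a divergent multi-echelon inventory system, \emph{European J. Oper. Res.} 111 (1998), 75--97.

\bibitem{ES} B. Efron and C. Stein, The jackknife estimate of variance, \emph{Ann. Statist.} 9 (1981), 586--596.

\bibitem{FZ} A. Federgruen and P. Zipkin, Approximations of dynamic, multilocation production and inventory problems, \emph{Management Sci.} 30 (1984), 69--84.

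\bibitem{HM} D. S. Hochbaum and W. Maass, Approximation schemes for covering and packing problems in image processing and VLSI, \emph{J. ACM} 32 (1985), 130--136.

\bibitem{Hu} M. Hu, A $5/2$ guarantee for echelon stock $(s,S)$ policies in one-warehouse multi-retailer systems, arXiv:2611.22468.

\bibitem{Kingman} J. F. C. Kingman, Some inequalities for the queue GI/G/1, \emph{Biometrika} 49 (1962), 315--324.

\bibitem{KOS} A. R. Klivans, R. O'Donnell, and R. A. Servedio, Learning intersections and thresholds of halfspaces, \emph{J. Comput. System Sci.} 68 (2004), 808--840.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{NJLS} A. Nemirovski, A. Juditsky, G. Lan, and A. Shapiro, Robust stochastic approximation approach to stochastic programming, \emph{SIAM J. Optim.} 19 (2009), 1574--1609.

\bibitem{RWW} M. I. Reiman, H. Wan, and Q. Wang, Asymptotically optimal inventory control for assemble-to-order systems, \emph{Stochastic Systems} 13 (2023); arXiv:1809.08271.

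\bibitem{RW12} M. I. Reiman and Q. Wang, A stochastic program based lower bound for assemble-to-order inventory systems, \emph{Oper. Res. Lett.} 40 (2012), 89--95.

\bibitem{RW15} M. I. Reiman and Q. Wang, Asymptotically optimal inventory control for assemble-to-order systems with identical lead times, \emph{Oper. Res.} 63 (2015), 716--732.

\bibitem{Rosling} K. Rosling, Optimal inventory policies for assembly systems under random demands, \emph{Oper. Res.} 37 (1989), 565--579.

\bibitem{ZJ} J. Zhang and P. Jaillet, Efficient online mirror descent stochastic approximation for multi-stage stochastic programming, arXiv:2506.15392.

\end{thebibliography}

\end{document}
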